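\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\MS}{\textup{SS}}
\newcommand{\CC}{\textup{CC}}
\newcommand{\Chr}{\textup{Ch}_{\textup{rel}}}
\newcommand{\Crit}{\textup{Crit}}
\newcommand{\ve}{\varepsilon}

\title{Milnor fibrations and relative characteristic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex constructible complex admits nearby cycles over a base of arbitrary dimension if and only if the fibers of its relative characteristic variety are Lagrangian. As applications, we show that (1) for holomorphic maps between manifolds, Thom regularity is equivalent to the existence of Milnor fibrations, so that it is a topological invariant and holds for all triangulable maps, and (2) the existence of nearby cycles passes to perverse subquotients and, for a perverse sheaf, depends only on the Euler characteristics of its stalks.
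\end{abstract}
\maketitle

\section{Introduction}
A holomorphic function has a Milnor fibration at every point. A holomorphic map whose target has dimension at least two need not have one, as the blow-up of a point shows. The classical sufficient condition is Thom's condition $a_f$. Hironaka \cite{Hir} proved that it can always be arranged over a curve. Sabbah \cite{Sab83} developed vanishing cycles for the stratified maps that satisfy it, the morphisms \emph{without blow-up}, and showed that a proper map becomes such a morphism after the base is modified.

In this paper, we settle the converse problem of deciding how much of Thom's condition is forced by the existence of nearby cycles. The answer is that it is forced exactly on the subvarieties that appear in the microsupport. In particular, it is forced on the open stratum of a manifold. It need not hold on all strata of any Whitney stratification.

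\subsection{Milnor fibrations and Thom regularity}
We begin with a purely topological definition. Let $f\colon X\to S$ be a morphism of complex spaces, let $K$ be a constructible complex on $X$ over a field $\kk$, and let $x\in X_s=f^{-1}(s)$. For a compact neighborhood $N$ of $x$, we write $\cH_N$ for the germ at $s$ of the sheaf $\bigoplus_iR^i(f|_N)_*(K|_N)$. The stalk of this sheaf at $t$ is $H^*(N\cap X_t,K)$.

\begin{definition}\label{def:stable}
The complex $K$ is \emph{stable} at $x$ if the direct system $\{\cH_N\}_N$ is essentially constant, that is, isomorphic as an ind-object to a single germ of a sheaf at $s$.
\end{definition}

Thus stability says that the cohomology of the local fibers stops depending on $N$, simultaneously for all $t$ near $s$.

Now suppose that $X$ and $S$ are manifolds and that $f$ is submersive on a dense open set. We call $f$ \emph{Thom regular} along an open subset $U\subseteq X_s$ if $U$ has a stratification with the following property: whenever regular points $y_i$ of $f$ tend to $x\in U$ and the spaces $\ker d_{y_i}f$ converge, their limit contains the tangent space of the stratum through $x$.

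We say that $f$ satisfies \emph{Milnor's condition} at $x$, in given local coordinates, if there is an $r>0$ such that for each $0<\ve\le r$ the fibers of $f$ are transverse to the spheres centered at $x$ at all regular points $y$ with $\ve\le|y-x|\le r$ and $f(y)$ sufficiently close to $s$.

An \emph{arc} is a holomorphic germ $\gamma\colon(\C,0)\to(S,s)$. It is \emph{admissible} at $x$ if, in some neighborhood of $x$, the fibers $X_{\gamma(\tau)}$ contain no critical point of $f$ for small $\tau\ne0$. The Milnor fiber along $\gamma$ is $B_\ve(x)\cap X_{\gamma(\tau)}$ for $0<|\tau|\ll\ve\ll1$.

\begin{theorem}\label{thm:maps}
Suppose that $f\colon X\to S$ is a holomorphic map of complex manifolds which is submersive on a dense open set, and that $U$ is an open subset of $X_s$. Then the following are equivalent:
\begin{enumerate}
\item $f$ is Thom regular along $U$;
\item $f$ satisfies Milnor's condition at every point of $U$;
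\item the constant sheaf $\kk_X$ is stable at every point of $U$;
\item for every $x\in U$, the Milnor fibers along all arcs admissible at $x$ have the same Euler characteristic.
\end{enumerate}
\end{theorem}

No flatness is assumed, and the singularities of the fibers are arbitrary. The implications starting from (1) are classical (see \cite{Sab83,HMS,Sab85}), and the point of the theorem is that they can be reversed. Since (3) makes no reference to the complex structure, we obtain:

\begin{coro}\label{cor:top}
For maps as in Theorem \ref{thm:maps}:
\begin{enumerate}
\item Thom regularity is invariant under homeomorphisms of the source and the target.
\item If $f$ is proper and triangulable, that is, topologically equivalent to a piecewise linear map, then $f$ is Thom regular along every fiber.
\end{enumerate}
\end{coro}

Shiota \cite{Shi} proved Thom's conjecture that proper Thom maps are triangulable. Part (2) is a converse for the open stratum. Earlier topological criteria for the condition $a_f$ are due to L\^e and Saito \cite{LS} and to Brian\c con, Maisonobe and Merle \cite{BMM}. They concern a single function and decide whether a given stratum satisfies $a_f$. In that case some stratification satisfying $a_f$ always exists, whereas here its existence is the question.

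\subsection{Nearby cycles over general bases and relative characteristic varieties}
Stability is local and is not affected by closed embeddings of the source or the target. By passing to the graph, we may therefore assume that $f$ is the projection
\[p\colon M\times S\to S,\]
with $M\subseteq\C^n$ and $S\subseteq\C^m$ open. Let $\rho\colon T^*(M\times S)\to T^*M\times S$ be the natural map. The \emph{relative characteristic variety} of $K$ is
\[\Chr(K)=\overline{\rho(\MS(K))}\subseteq T^*M\times S,\]
where $\MS(K)$ is the microsupport. It is an analytic set (see \S\ref{subsec:conormal}), and we write $\Chr(K)_s\subseteq T^*M$ for its fiber over $s$. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that $K$ is a constructible complex on $M\times S$, that $s\in S$, and that $U\subseteq M$ is open. Then the following are equivalent:
\begin{enumerate}
\item $K$ is stable at every point of $U\times\{s\}$;
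\item $\Chr(K)_s\cap T^*U$ has dimension at most $n$;
\item $\Chr(K)_s\cap T^*U$ is Lagrangian or empty.
\end{enumerate}
In this case, for each $x\in U$ the germ at $s$ of $Rp_*(K|_{B_\ve(x)\times S})$ is independent of $\ve$ for $\ve$ small. This germ is complex constructible, and its formation commutes with every holomorphic base change.
\end{theorem}

In the terminology of Henry, Merle and Sabbah \cite{HMS}, condition (2) says that $p|_Z$ is without blow-up in codimension zero along $U\times\{s\}$ for every $Z$ whose conormal space is a component of $\MS(K)$. Notice that $K$ need not be perverse and that these subvarieties need not dominate $S$.

The theorem has several consequences that are not visible from Definition \ref{def:stable}.

\begin{coro}\label{cor:perv}
Fix $s$ and $U$, and call a complex stable if it is so at every point of $U\times\{s\}$.
\begin{enumerate}
\item $K$ is stable if and only if all its perverse cohomology sheaves are. Subquotients of stable perverse sheaves and Verdier duals of stable complexes are stable.
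\item The stability of a perverse sheaf depends only on the Euler characteristics of its stalks, and not on the coefficient field.
\item The external product over $S$ of complexes that are stable along $U$ and $U'$ respectively is stable along $U\times U'$.
\item For any $K$, the closure in $M$ of the set of $x$ such that $K$ is not stable at $(x,s)$ is an analytic set without isolated points.
\end{enumerate}
\end{coro}

The next example shows that in both theorems one has to look at all points of an open subset of the fiber.

\begin{example}
We consider $f(x,y,z)=(xy,xz)$. For $t\neq0$, the fiber over $t$ is parametrized by $x\in\C^*$, and the square of the norm on it is $|x|^2+|t|^2/|x|^2$. Its only critical value is $2|t|$. Hence Milnor's condition holds at the origin, and $\kk_X$ is stable there. At a point $(0,b,c)\neq0$, the Milnor fiber along a nonconstant arc $\gamma$ is a disc if $\gamma$ has tangent direction $[b:c]$, and is empty otherwise. So $f$ is not Thom regular along any neighborhood of the origin in $X_0$.
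\end{example}

For real analytic maps that have a Milnor fibration at a point without being Thom regular, see \cite{PT}.

\subsection{Thom stratifications}
A \emph{Thom stratification} of $f$ consists of complex analytic Whitney stratifications of the source and the target such that each stratum of the source is mapped submersively to a stratum of the target, and every pair of adjacent strata satisfies $a_f$. This is the kind of hypothesis used in \cite{Sab83}. It is strictly stronger than the existence of Milnor fibrations, and it is not a topological invariant.

\begin{theorem}\label{thm:example}
There is a polynomial map germ $(\C^6,0)\to(\C^3,0)$ which has no Thom stratification, but is topologically equivalent to a germ that has one. In particular, it satisfies the conditions of Theorem \ref{thm:maps} along all fibers near the origin.
\end{theorem}

\subsection{Key ideas in the proofs}
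We study $K$ through its ordinary nearby cycles $\psi_\gamma K$ along all arcs $\gamma$. The characteristic cycle formula of Ginsburg and Sabbah for nearby cycles over a curve leads to the equality
\[\Chr(K)_s=\bigcup_\gamma\MS(\psi_\gamma K),\]
see Proposition \ref{prop:sweep}. Hence the fiber is too large exactly when the microsupport of $\psi_\gamma K$ moves with $\gamma$.

The main step is to show that stability prevents this. Stability provides, at each point, Milnor radii that work for all arcs at once. These radii are described by a subanalytic condition, so they can be chosen continuously along the strata of a stratification. It follows that all the complexes $\psi_\gamma K$ are constructible with respect to this one stratification (Proposition \ref{prop:uniform}).

The opposite implication is the usual argument with small spheres, in the microlocal form of Kashiwara and Schapira \cite{KS}. The numerical criterion in Theorem \ref{thm:maps}(4) follows directly from the above equality and is close to the specialization theory of \cite{Sab85}.

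\subsection{Relations to other work}
In \'etale cohomology, Deligne's nearby cycles over a general base need not commute with base change. Orgogozo \cite{Org} proved that they do after a modification of the base, and Lu and Zheng \cite{LZ} studied their duality. Theorem \ref{thm:main} gives an exact geometric criterion for the complex analytic counterpart of this base change property. We do not treat the \'etale case.

Conditions on the fibers of relative characteristic varieties also serve as hypotheses in Nadler's criterion for commuting nearby cycles \cite{Nad} and in Liao's work on Chern classes of vanishing cycles \cite{Liao}. Our results give such conditions a topological meaning.

\subsection{Outline}
In \S\ref{sec:rel}, we describe the fibers of relative characteristic varieties by means of arcs. Theorem \ref{thm:main} and Corollary \ref{cor:perv} are proved in \S\ref{sec:stable}. The results about maps are proved in \S\ref{sec:maps}.

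\subsection{Convention}
Constructible complexes are bounded and have finite dimensional stalks. They are complex constructible unless stated otherwise. Strata are connected, $B_a(x)$ is a closed ball, and constant arcs are allowed. We write $K_t=K|_{M\times\{t\}}$, and $g^{-1}K$ for the pullback of $K$ under a base change $g\colon S'\to S$. Real and complex cotangent bundles are identified by taking real parts. ``Almost every'' refers to Lebesgue measure on the smooth locus of an irreducible analytic set.

\section{Relative characteristic varieties}\label{sec:rel}

\subsection{Relative conormal spaces}\label{subsec:conormal}
We first recall some standard facts from \cite[Chapters VIII--X]{KS} and \cite[Chapters 5 and 6]{Sch}. Let $K$ be constructible with respect to a Whitney stratification. Then $\MS(K)$ is the union of the closures of the conormal bundles of those strata whose normal Morse data are nonzero. Normal Morse data are unchanged by restriction to a submanifold transverse to all strata. Up to a shift, they are exact for the perverse $t$-structure. Consequently
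\begin{equation}\label{eq:perv}
\MS(K)=\bigcup_i\MS({}^pH^iK),
\end{equation}
and the microsupport of a perverse sheaf is the support of its characteristic cycle. This cycle is effective, is additive in exact sequences, and depends only on the Euler characteristics of the stalks.

For an irreducible analytic subset $Z\subseteq M\times S$, let $Z^\circ$ be the set of smooth points at which $p|_Z$ has maximal rank. The \emph{relative conormal space} of $Z$ is
\[C_Z=\overline{\{(x,\xi,t)\mid (x,t)\in Z^\circ,\ \xi|_{T_xZ_t}=0\}}\subseteq T^*M\times S.\]
It is an irreducible conic analytic set \cite{HMS}, and it is the closure of the image of the conormal space of $Z$ under $\rho$. Thus $\Chr(K)$ is the locally finite union of the sets $C_Z$, where the conormal space of $Z$ runs over the components of $\MS(K)$.

\begin{lemma}\label{lm:est}
Let $K$ be constructible on $M\times S$.
\begin{enumerate}
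\item For a holomorphic map of manifolds $g\colon S'\to S$, we have
\[\Chr(g^{-1}K)\subseteq\Chr(K)\times_SS'.\]
In particular, $\MS(K_t)\subseteq\Chr(K)_t$.
\item Let $T\subseteq S$ be a closed submanifold and let $j$ be the inclusion of $M\times(S\setminus T)$. Then $\Chr(j_!j^{-1}K)$ is contained in the closure of $\Chr(K)|_{S\setminus T}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Corollary 6.4.4]{KS}, $\MS(g^{-1}K)\subseteq(\mathrm{id}\times g)^\#\MS(K)$. By the definition of the right-hand side, for each of its points $(x,t';\xi,\eta')$ there are points $(x_i,t_i;\xi_i,\eta_i)\in\MS(K)$ with $(x_i,\xi_i,t_i)\to(x,\xi,g(t'))$. This gives (1).

By \cite[Proposition 6.3.2]{KS}, the part of $\MS(j_!j^{-1}K)$ over $M\times T$ lies in
\[\MS(j^{-1}K)\,\widehat{+}\,T^*_{M\times T}(M\times S).\]
A covector in this set is a limit of sums of a covector in $\MS(j^{-1}K)$ and a covector conormal to $M\times T$. The latter has no component in $T^*M$, and (2) follows.
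\end{proof}

\subsection{Restriction to fibers}
The inclusion $\MS(K_t)\subseteq\Chr(K)_t$ can be strict. However, the microsupports of the restrictions fill up almost all of every component, including the components that do not dominate $S$.

\begin{lemma}\label{lm:ae}
Let $C$ be an irreducible component of $\Chr(K)$. Then $(x,\xi)\in\MS(K_t)$ for almost every $(x,\xi,t)\in C$.
\end{lemma}
\begin{proof}
Outside a proper analytic subset of $C$, the set $\Chr(K)$ is smooth and $C\to S$ has constant rank. It is enough to work near one such point. After shrinking $S$, we can find an open neighborhood $\Omega\subseteq T^*M\times S$ of this point and a closed submanifold $T\subseteq S$ such that $\Chr(K)\cap\Omega=C\cap\Omega$ is a connected manifold mapping submersively to $T$.

By Lemma \ref{lm:est}(2), $\Chr(j_!j^{-1}K)$ does not meet $\Omega$. Let $K'=K|_{M\times T}$, and let $i$ be the inclusion of $M\times T$. The triangle
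\[j_!j^{-1}K\to K\to i_*K'\xrightarrow{+1}\]
shows that $K$ and $i_*K'$ have the same microsupport in the open set $\rho^{-1}(\Omega)$. Since $\Chr(i_*K')=\Chr(K')$, we obtain
\[\Chr(K')\cap\Omega=C\cap\Omega.\]

Choose a Whitney stratification of $M\times T$ adapted to $K'$. Then $\Chr(K')$ is the union of the sets $C_{\overline Z}$ over the strata $Z$ with nonzero normal Morse data. The part of $C_{\overline Z}$ that does not lie over $Z\cap\overline Z^\circ$ is a nowhere dense analytic subset. Hence, for almost every $(x,\xi,t)\in C\cap\Omega$, the point $(x,t)$ belongs to such a stratum $Z$ and $\xi$ is conormal to $Z_t$.

By Sard's theorem, $M\times\{t\}$ is transverse to all strata for almost every $t\in T$. As $C\cap\Omega\to T$ is a submersion, this excludes only a null subset of $C\cap\Omega$. For the remaining points, $K_t$ has the same nonzero normal Morse data along $Z_t$ as $K'$ has along $Z$. Therefore $(x,\xi)\in\MS(K_t)$.
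\end{proof}

\subsection{Nearby cycles along arcs}
Let $F$ be constructible on $M\times\Delta$, where $\Delta$ is a disc with coordinate $\tau$, and let $\psi F$ be its nearby cycle complex on $M$. We use the following formula.

\begin{theorem}[{\cite[Theorem 5.5]{Gin}, \cite[\S4]{Sab85}, \cite[\S3]{BMM}}]\label{thm:gs}
Suppose that $F$ is perverse and that $\CC(F)=\sum m_Z[T^*_Z(M\times\Delta)]$. Then
\[\CC(\psi F[-1])=\sum m_Z\,[C_Z\cap\{\tau=0\}],\]
where the sum is over those $Z$ on which $\tau$ is not constant, and the intersections are counted with multiplicities.
\end{theorem}

This is a statement about constructible functions, so it holds over any field $\kk$. The functor $\psi[-1]$ is perverse exact. By \eqref{eq:perv}, it follows that for an arbitrary constructible $F$,
\begin{equation}\label{eq:psi}
\MS(\psi F)=\overline{\Chr(F)|_{\tau\neq0}}\cap\{\tau=0\}.
\end{equation}
For an arc $\gamma$ at $s$, we put $\psi_\gamma K=\psi(\gamma^{-1}K)$.

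\begin{prop}\label{prop:sweep}
We have
\[\Chr(K)_s=\bigcup_\gamma\MS(\psi_\gamma K).\]
More precisely, let $C$ be a component of $\Chr(K)$, let $A\subseteq C$ be a null set, and let $(x,\xi,s)\in C$. Then there is an arc $\widetilde\gamma$ in $C$ through this point, with image $\gamma$ in $S$, such that $(x,\xi)\in\MS(\psi_\gamma K)$ and $\widetilde\gamma(\tau_i)\notin A$ for some sequence of nonzero numbers $\tau_i\to0$.
\end{prop}
\begin{proof}
The inclusion $\supseteq$ follows from \eqref{eq:psi} and Lemma \ref{lm:est}(1). It remains to prove the precise statement.

By Lemma \ref{lm:ae}, we may enlarge $A$ so that every $(x',\xi',t)\in C\setminus A$ satisfies $(x',\xi')\in\MS(K_t)$. If $C$ is a point, the constant arc works. Otherwise take a resolution of singularities $\widetilde C\to C$ and local coordinates on $\widetilde C$ centered at a point above $(x,\xi,s)$. The preimage of $A$ is a null set. By Fubini's theorem, almost every complex line through the origin meets it in a null subset of the line.

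Let $\widetilde\gamma(\tau)=(x(\tau),\xi(\tau),\gamma(\tau))$ be the image in $C$ of such a line. There are nonzero $\tau_i\to0$ with $\widetilde\gamma(\tau_i)\notin A$, and then
\[(x(\tau_i),\xi(\tau_i))\in\MS(K_{\gamma(\tau_i)})\subseteq\Chr(\gamma^{-1}K)_{\tau_i}.\]
By \eqref{eq:psi}, the limit $(x,\xi)$ lies in $\MS(\psi_\gamma K)$.
\end{proof}

\section{Stable complexes}\label{sec:stable}

\subsection{A common stratification for all arcs}
For a compact ball $N\subseteq M$ and an arc $\gamma$, we set
\[H_\gamma(N)=\varinjlim_{\delta\to0}H^*(N\times(0,\delta),\gamma^{-1}K),\]
where $(0,\delta)\subseteq\Delta$ is a real interval. The direct image of $\gamma^{-1}K|_{N\times\Delta}$ on $\Delta$ is $\R$-constructible. Hence
\begin{equation}\label{eq:fiber}
H_\gamma(N)\simeq H^*(N,K_{\gamma(\tau)})\quad\text{for }0<\tau\ll1,
\end{equation}
compatibly with restriction to a smaller ball. In particular, $H_\gamma(N)$ is finite dimensional.

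By the Milnor--L\^e fibration theorem for the function $\tau$, nearby cycles can be computed along the positive real axis. Thus an element of $H_\gamma(N)$ defines a section of the sheaf $\mathscr F_\gamma=\bigoplus_i\cH^i(\psi_\gamma K)$ over the interior of $N$, and
\begin{equation}\label{eq:stalk}
\mathscr F_{\gamma,x}=\varinjlim_{a\to0}H_\gamma(B_a(x)).
\end{equation}

\begin{prop}\label{prop:uniform}
Let $M'$ be an open ball that is relatively compact in $M$, and suppose that $K$ is stable at every point of $M'\times\{s\}$. Then there is a subanalytic stratification of $M'$ such that, for every arc $\gamma$ at $s$, the sheaf $\mathscr F_\gamma$ is locally constant on all strata.
\end{prop}
\begin{proof}
We shrink $S$ to a relatively compact ball and use only radii up to a fixed number smaller than the distance from $M'$ to the boundary of $M$. For $x\in M'$, $t\in S$ and $a\ge b\ge0$, let $\beta(x,a,b,t)$ be the rank of the restriction map
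\[H^*(B_a(x),K_t)\to H^*(B_b(x),K_t).\]
These maps are the stalks of a morphism between two proper direct images of $\R$-constructible complexes to the space of parameters $(x,a,b,t)$. Such direct images are $\R$-constructible \cite[Proposition 8.4.8]{KS}, and they are defined near the closure of our bounded parameter set. Therefore $\beta$ is definable in the o-minimal structure $\R_{\rm an}$ of globally subanalytic sets (see \cite{DM}).

For $r\ge r'>0$, we consider the following condition on $(x,r,r')$:
\begin{itemize}
\item[$(\star)$] for every $a\in(0,r]$ and every sufficiently small $b>0$, there is a neighborhood of $s$ on which $\beta(x,a,b,t)=\beta(x,r,r',t)$.
\end{itemize}
It is a first order condition on $\beta$, and so it is definable.

\emph{Step 1. For each $x\in M'$, condition $(\star)$ holds when $0<r'\ll r\ll1$.}
Let $\cH_a$ be the germ at $s$ associated with $B_a(x)$. These germs form a cofinal subsystem of the system in Definition \ref{def:stable}. By stability, there are a germ $\cH$, compatible maps $\pi_a\colon\cH_a\to\cH$, and compatible sections $\sigma_a$ of $\pi_a$ for all small $a$, with the following property: for each such $a$, the restriction $\cH_a\to\cH_b$ equals $\sigma_b\pi_a$ once $b$ is small enough. Since $\pi_a$ is surjective and $\sigma_b$ is injective, we get $\beta(x,a,b,t)=\dim\cH_t$ for $t$ near $s$. This applies to $(a,b)=(r,r')$ as well, and $(\star)$ follows.

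\emph{Step 2. If $(\star)$ holds, then for every arc $\gamma$ the map $H_\gamma(B_r(x))\to\mathscr F_{\gamma,x}$ is surjective, and its kernel restricts to zero in $H_\gamma(B_{r'}(x))$.}
Let $d$ be the rank of $H_\gamma(B_r(x))\to H_\gamma(B_{r'}(x))$. By $(\star)$ and \eqref{eq:fiber}, the map $H_\gamma(B_a(x))\to H_\gamma(B_b(x))$ has rank $d$ for every $a\le r$ and all small $b$. By \eqref{eq:stalk} and finite dimensionality, the image of $H_\gamma(B_a(x))$ in $\mathscr F_{\gamma,x}$ has dimension $d$. As $a$ decreases, these images increase and exhaust the stalk. Hence each of them is the whole stalk. The map from $H_\gamma(B_r(x))$ to the stalk factors through $H_\gamma(B_{r'}(x))$, and both it and the first factor have rank $d$. So they have the same kernel.

\emph{Step 3. Construction of the stratification.}
Let $P$ be the set of $(x,r,r')$ with $0<r'\le r/4$ such that $(\star)$ holds for both $(x,r,r')$ and $(x,r/4,r')$. It is definable, and it surjects onto $M'$ by Step 1. By definable choice and stratification \cite{DM}, there are a finite subanalytic stratification of $M'$ and a section $x\mapsto(x,r(x),r'(x))$ of $P\to M'$ that is continuous on each stratum. No arc has been used in these choices.

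Fix a point $x_0$ of a stratum $Y$, and put $N=B_{r(x_0)/2}(x_0)$. By continuity, $x_0$ has a neighborhood $Y_0$ in $Y$ such that for all $x,y\in Y_0$,
\[B_{r(x)/4}(x)\subseteq N\subseteq B_{r(x)}(x)\quad\text{and}\quad|y-x|<r'(x).\]
Let $\gamma$ be any arc. By Step 2 for the radius $r(x)$, the map
\[e_x\colon H_\gamma(N)\to\mathscr F_{\gamma,x}\]
is surjective. By Step 2 for the radius $r(x)/4$, an element of $\ker e_x$ restricts to zero on $B_{r'(x)}(x)$, and so it lies in $\ker e_y$. By symmetry, $\ker e_x$ does not depend on $x\in Y_0$. Therefore the constant sheaf with fiber $H_\gamma(N)/\ker e_{x_0}$ maps isomorphically to $\mathscr F_\gamma|_{Y_0}$.
\end{proof}

\subsection{Small spheres}
\begin{lemma}\label{lm:spheres}
Suppose that $\Chr(K)_s$ is Lagrangian or empty over a neighborhood of $x$, and put $\varphi(y)=|y-x|^2$. Then there is an $r>0$ with the following property. For each $0<\ve\le r$ there is a neighborhood $V$ of $s$ such that
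\[d\varphi(y)\notin\Chr(K)_t\quad\text{for }t\in V\text{ and }\ve\le|y-x|\le2r.\]
\end{lemma}
\begin{proof}
By the microlocal Bertini--Sard theorem \cite[Proposition 8.3.12]{KS}, the small values of $\varphi$ at points $y$ with $d\varphi(y)\in\Chr(K)_s$ form a discrete set. We choose $r$ so that none of them lies in $(0,4r^2]$. The graph of $d\varphi$ over the shell $\ve\le|y-x|\le2r$ is compact, and its product with $\{s\}$ misses the closed set $\Chr(K)$. The same is then true for all nearby $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Assume (1), and let $M'$ be an open ball that is relatively compact in $U$. We refine the stratification of Proposition \ref{prop:uniform} to a $\mu$-stratification $\{Y_\alpha\}$, using \cite[Theorem 8.3.20]{KS}. By \cite[Proposition 8.4.1]{KS}, for every $\gamma$ we have
\[\MS(\psi_\gamma K)\cap T^*M'\subseteq\bigcup_\alpha T^*_{Y_\alpha}M'.\]
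The right-hand side is subanalytic of real dimension $2n$. By Proposition \ref{prop:sweep} it contains $\Chr(K)_s\cap T^*M'$, and this proves (2).

By Proposition \ref{prop:sweep} again, $\Chr(K)_s\cap T^*U$ is a union of closed Lagrangian analytic sets, each of pure dimension $n$. If (2) holds, each of them is a union of irreducible components of $\Chr(K)_s\cap T^*U$. So (2) implies (3).

Assume (3), and take $x\in U$. With the notation of Lemma \ref{lm:spheres}, Lemma \ref{lm:est}(1) shows that $d\varphi$ avoids $\MS(K_t)$ on the shell for $t\in V$. By the microlocal Morse lemma \cite[Corollary 5.4.19]{KS}, the cohomology of $K_t$ on the open ball of radius $2r$ restricts isomorphically to both $B_r(x)$ and $B_\ve(x)$. By proper base change,
\begin{equation}\label{eq:iso}
Rp_*(K|_{B_r(x)\times V})\to Rp_*(K|_{B_\ve(x)\times V})
\end{equation}
is an isomorphism. Thus $K$ is stable at $(x,s)$, and the germ is independent of $\ve$. Both sides of \eqref{eq:iso} are proper direct images, so they commute with any base change.

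It remains to prove constructibility. Write $B=B_\ve(x)$. The complex $Rp_*(K|_{B\times V})$ is $\R$-constructible. By Lemma \ref{lm:spheres} and the fact that $\Chr(K)$ is $\C^*$-conic, no covector of $\MS(K)$ over $\partial B\times V$ has a nonzero real multiple of $d\varphi$ as its component in $T^*M$. In particular, $\partial B\times V$ is noncharacteristic for $K$. The estimates \cite[Propositions 5.4.14 and 5.4.4]{KS} for tensor products and proper direct images now give
\[\MS(Rp_*(K|_{B\times V}))\subseteq\{(t,\eta)\mid(y,t;0,\eta)\in\MS(K)\text{ for some }y\in B\}.\]
The right-hand side is closed, subanalytic and $\C^*$-conic. It is isotropic by \cite[Proposition 8.3.11]{KS}. Complex constructibility follows from \cite[Theorem 8.5.5]{KS}.\qed

\begin{proof}[Proof of Corollary \ref{cor:perv}]
Condition (2) of Theorem \ref{thm:main} depends only on $\MS(K)$, and it can be checked on each component separately. Parts (1) and (2) therefore follow from the facts recalled in \S\ref{subsec:conormal}, together with the invariance of the microsupport of a constructible complex under duality.

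The external product of $K$ and $K'$ over $S$ is the pullback of $K\boxtimes K'$ under the diagonal $S\to S\times S$. By Lemma \ref{lm:est}(1), the fiber at $s$ of its relative characteristic variety lies in $\Chr(K)_s\times\Chr(K')_s$. This gives (3).

By Theorem \ref{thm:main}, the closed set in (4) is the image in $M$ of the union of the components of $\Chr(K)_s$ of dimension greater than $n$. Each such component is conic, so its image is a closed irreducible analytic set. This image is not a point, because a cotangent fiber has dimension $n$.
\end{proof}

\section{Holomorphic maps}\label{sec:maps}

\subsection{Thom regularity}
\begin{proof}[Proof of Theorem \ref{thm:maps}]
After shrinking $X$, we may assume that $U=X_s$. In a coordinate chart $M$ of $X$, we let $K$ be the constant sheaf on the graph of $f$. Then $\Chr(K)$ is identified with
\[C_f=\overline{\{(y,\xi)\mid y\notin\Crit(f),\ \xi|_{\ker d_yf}=0\}}\subseteq T^*X.\]
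Condition (1) says that $(C_f)_s$ is contained in the union of the conormal bundles of a stratification of $X_s$. This implies $\dim(C_f)_s\le n$. Conversely, if this inequality holds, then $(C_f)_s$ is a conic Lagrangian analytic set, and such a set is always contained in the union of the conormal bundles of a stratification \cite[\S8.5]{KS}. Hence (1) is equivalent to $\dim(C_f)_s\le n$. By Theorem \ref{thm:main} it is equivalent to (3), and by Lemma \ref{lm:spheres} it implies (2).

Assume (2), and let $\gamma_1$ and $\gamma_2$ be admissible at $x$. Choose $\ve\le r$ so small that $B=B_\ve(x)$ computes both Milnor fibers and contains no critical point over $\gamma_1(\tau)$ or $\gamma_2(\tau)$ for small $\tau\ne0$. The set $D=f(B\cap\Crit(f))$ is closed and subanalytic of real codimension at least two. Let $V$ be a sufficiently small ball around $s$. By Milnor's condition and Ehresmann's theorem,
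\[B\cap f^{-1}(V\setminus D)\to V\setminus D\]
is a locally trivial fibration, possibly with empty fiber. Its base is connected, so the two Milnor fibers are diffeomorphic. This proves (4).

Finally, assume (4). Let $N$ be a compact coordinate ball with interior $N^\circ$. Call an arc admissible if it is so at every point of $N^\circ\cap X_s$. For such an arc, near $N^\circ\times\{0\}$ and away from $\tau=0$, the sheaf $\gamma^{-1}K$ is the constant sheaf on a submanifold of pure dimension $n-m+1$. Hence $\psi_\gamma K[n-m]$ is perverse on $N^\circ$. By (4), the Euler characteristics of its stalks do not depend on $\gamma$. Neither does its microsupport, which we call $\Lambda$.

We claim that $(C_f)_s\cap T^*N^\circ\subseteq\Lambda$. Put $D=f(N\cap\Crit(f))$. The map $C_f\to S$ is generically submersive, so the preimage $A$ of $D$ is a null set. Given $(x,\xi)\in(C_f)_s$ with $x\in N^\circ$, Proposition \ref{prop:sweep} provides an arc $\gamma$ with $(x,\xi)\in\MS(\psi_\gamma K)$ and $\gamma(\tau_i)\notin D$ for a sequence $\tau_i\to0$.

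Suppose that $\gamma$ is not admissible at some $y\in N^\circ\cap X_s$. Then the analytic set
\[\{(y',\tau)\mid y'\in\Crit(f),\ f(y')=\gamma(\tau)\}\]
has a branch at $(y,0)$ on which $\tau$ is not constant. The function $\tau$ is open on this branch, so $\gamma(\tau)\in D$ for all small $\tau$. This is a contradiction. Hence $\gamma$ is admissible and the claim holds. It gives $\dim(C_f)_s\le n$, which is (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
Part (1) holds because the stability of $\kk_X$ is a topological condition.

For Part (2), it suffices to show that $\kk_X$ is stable at every point $x$. We identify $f$ with a simplicial map, and we subdivide so that $x$ and $s=f(x)$ are vertices. Let $b$ and $c$ be their barycentric coordinate functions. The sets $N_\lambda=\{b\ge\lambda\}$, for $0<\lambda<1$, form a fundamental system of compact neighborhoods of $x$.

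Suppose that $c(t)>\lambda$. For a point of $N_\lambda\cap X_t$, the vertices lying over $s$ carry total weight $c(t)$, and the simplex supporting the point contains $x$. We move all of this weight linearly to $x$ and leave the other weights unchanged. This is a deformation retraction of $N_\lambda\cap X_t$ onto $\{b=c(t)\}\cap X_t$, a set that does not depend on $\lambda$. Hence all transition maps between the germs $\cH_{N_\lambda}$ are isomorphisms.
\end{proof}

\subsection{A map without Thom stratifications}
We use the family of Brian\c con and Speder \cite{BS},
\[F(u,\tau)=z^5+\tau zy^6+y^7x+x^{15},\qquad u=(x,y,z).\]
For small $\tau$, the function $F(\cdot,\tau)$ has an isolated singularity and is weighted homogeneous with weights $(1,2,3)$. The family of functions is therefore topologically trivial \cite{DG}. That is, there is a homeomorphism germ $(u,\tau)\mapsto(\Phi_\tau(u),\tau)$ with $F(\Phi_\tau(u),\tau)=F(u,0)$. By \cite{BS}, the smooth part of $\{F=0\}$ fails the Whitney conditions along the $\tau$-axis at $\tau=0$.

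\begin{proof}[Proof of Theorem \ref{thm:example}]
On $\C^6$ with coordinates $(u,w,s_1,s_2)$, we define
\[f=(F(u,s_1+ws_2),s_1,s_2)\quad\text{and}\quad f_0=(F(u,0),s_1,s_2).\]
The homeomorphism that replaces $u$ by $\Phi_{s_1+ws_2}(u)$ transforms $f$ into $f_0$. The map $f_0$ has a Thom stratification, given by the three sets $\{F(u,0)\ne0\}$, $\{F(u,0)=0,\ u\neq0\}$ and $\{u=0\}$. So it is Thom regular along every fiber, and by Corollary \ref{cor:top} the same holds for $f$ near the origin.

Suppose that $f$ has a Thom stratification near the origin. Every point of the hyperplane $H=\{0\}\times\C^2$ near $0$ is a critical value, so $H$ meets no open stratum of the target. Since $H$ has codimension one, the frontier condition shows that it is locally a union of strata. Hence the hypersurface $Y=f^{-1}(H)$ is a union of Whitney strata.

In the coordinates $(u,\tau,w,s_2)$, where $\tau=s_1+ws_2$, the hypersurface $Y$ is the product of $\{F=0\}$ with $\C^2$. We put
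\[\Sigma=\{u=0\}\quad\text{and}\quad W=\{u=0,\ \tau=0\}.\]
By Teissier's theorem \cite[Chapter V]{Tei}, the smooth part of $Y$ satisfies the Whitney conditions along a connected submanifold if and only if the sequence of polar multiplicities of $Y$ is constant on it. Near the origin, this sequence is constant on each of $Y\setminus\Sigma$, $\Sigma\setminus W$ and $W$. Its three values are distinct, because $Y$ is singular exactly along $\Sigma$ and the Whitney conditions along $\Sigma$ fail on $W$. Thus $W$ is a union of strata.

In the coordinates $(w,s_2)$ on $W$, we have
\[f|_W=(0,-ws_2,s_2).\]
This map is an immersion outside the line $\ell=\{s_2=0\}$, which it contracts to a point. Since $f$ has constant rank on each stratum, $\ell$ does not meet the open stratum $W^\circ$ of $W$. So an open subset of $\ell$ is a stratum in the closure of $W^\circ$. The condition $a_f$ for this pair requires the tangent line of $\ell$ to lie in the limit of the spaces $\ker d(f|_{W^\circ})$. These spaces are zero, which is a contradiction.
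\end{proof}

\end{document}
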